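# Arithmetic in the Hecke category: Andersen's conjecture fails for all large primes, and the bound in Lusztig's conjecture is superexponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Andersen's conjecture on tilting characters in the lowest $p^2$-alcove is false for $SL_{10}$ in every sufficiently large characteristic. We also show that, for large $n$, Lusztig's character formula for $SL_n$ fails at every prime $p$ with $n<p\le n^{cn}$. Under a weak hypothesis on Fermat numbers, it fails at primes doubly exponential in $n$. All three results come from a gluing theorem for intersection forms, proved in Abe's bimodule model of the Hecke category.

## 1. Introduction

Two conjectures predict a range in which the representations of $SL_n$ in characteristic $p>n$ are governed by Kazhdan–Lusztig polynomials.

**Lusztig's conjecture** [Lu] concerns simple modules. For fixed $n$ it holds when $p$ is large [AJS], and Fiebig [Fi] gave an enormous explicit bound.

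Call $p$ a *torsion prime for $SL_n$* if the $p$-canonical basis of the Hecke algebra of $S_n$ differs from the Kazhdan–Lusztig basis. This property passes from $n$ to $n+1$. Lusztig's formula fails at every torsion prime $p>n$; see [So2] and [Wi, §7]. Williamson, with Kontorovich and McNamara, proved that the largest torsion prime grows at least exponentially in $n$ [Wi]. To our knowledge this has remained the best lower bound; see [BT] for a recent account.

**Andersen's conjecture** [An] concerns tilting modules. Let $T(\lambda)$ be the indecomposable tilting module of highest weight $\lambda$, and let $T_q(\lambda)$ be its analogue for the quantum group at a complex $p$-th root of unity. Write $\|\lambda\|=\langle\lambda+\rho,\alpha_0^\vee\rangle$, where $\alpha_0$ is the highest root. The conjecture says that
$$\operatorname{ch}T(\lambda)=\operatorname{ch}T_q(\lambda)\qquad\text{whenever }\|\lambda\|<p^2 .$$
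It is the first step of the Lusztig–Williamson philosophy of generations [LW, EH]. It holds for $SL_2$. For large $p$ it also holds when $\lambda-(p-1)\rho$ is dominant, by Lusztig's formula and Donkin's tensor product theorem [Do1].

Williamson's examples refute Andersen's conjecture for only finitely many $p$ in each rank. The question is therefore whether, like Lusztig's conjecture, it holds for fixed $n$ and $p\gg0$. We know of no published answer. (Elias and Hazi [EH] cite an item by Williamson entitled *On Andersen's conjecture for tilting modules*, which we have not been able to consult.)

**Theorem A.** *Let $\varepsilon>0$.*

1. *Fix $n\ge10$. For every sufficiently large prime $p$, there is a dominant weight $\lambda$ of $SL_n$ with $\|\lambda\|\le p^{7/4+\varepsilon}$ and $\operatorname{ch}T(\lambda)\ne\operatorname{ch}T_q(\lambda)$.*
2. *If $n$ is fixed and large enough in terms of $\varepsilon$, the same holds with $\|\lambda\|\le p^{1+\varepsilon}$.*

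The bound in (2) cannot be replaced by $O(p)$. Such weights involve finitely many elements of the affine Weyl group, and each has finitely many exceptional primes. By Schur–Weyl duality [Do1, Do2], part (1) also shows that James's conjecture for symmetric groups fails, for every large $p$, on partitions with at most ten rows.

**Theorem B.** *There is a constant $C$ such that every sufficiently large prime $p$ is a torsion prime for $SL_n$ whenever*
$$n\ge C\,\frac{\log p}{\log\log p}.$$
*Hence there is $c>0$ such that, for all large $n$, Lusztig's formula for $SL_n$ fails at every prime $p$ with $n<p\le n^{cn}$.*

**Theorem C.** *There is a constant $C$ such that, for all large $m$, every prime factor of $F_m=2^{2^m}+1$ is a torsion prime for $SL_n$ whenever $n\ge Cm$.*

These three theorems are unconditional. Theorem C has the following conditional consequence. Suppose that, for some $\theta<2$, infinitely many $F_m$ have at most $\theta^m$ prime factors counted with multiplicity. Each such $F_m$ has a prime factor of size at least $2^{(2/\theta)^m}$. Then, for some $c>0$ and infinitely many $n$, Lusztig's formula for $SL_n$ fails at a prime $p>\exp\exp(cn)$.

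**Method.** We regard the multiplicity space of an indecomposable Soergel bimodule as a module over a polynomial ring. Two such modules can be glued at several places, and the ranks of the groups only add (§3). This lets us add numbers (§4) and extract eigenvalues (§6) inside the Hecke category. A word of length $2L+2$ in the affine symmetric group on three letters supplies the number $(L+1)/L$ (§5).

The idea of spending extra strands to insert Euler classes into an intersection form is due to Williamson [Wi]. The way we move strands past each other is related to interval pattern embeddings [WY].

## 2. Multiplicity modules

Throughout, $p\ge5$ is a prime and $\mathcal O=\mathbb Z_p$. Unadorned tensor products are over $\mathcal O$.

### 2.1. The Hecke category

Let $W_n$ be the group of bijections $w:\mathbb Z\to\mathbb Z$ with $w(i+n)=w(i)+n$ and $\sum_{i=1}^n(w(i)-i)=0$. We say that the *strand* $w(j)$ occupies the *position* $j$. For $n\ge2$, right multiplication by the simple reflection $s_j=s_{j+n}$ exchanges the strands in positions $j$ and $j+1$, periodically. Call $w$ *dominant* if
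$$w^{-1}(1)<\dots<w^{-1}(n),$$
that is, if $w$ is minimal in $S_nw$.

Let $\Bbbk$ be $\mathcal O$, $\mathbb F_p$ or $\mathbb Q_p$. Put $R=\Bbbk[x_1,\dots,x_n]$, with $x_{j+n}=x_j$, action $w(x_j)=x_{w(j)}$, and simple roots $x_j-x_{j+1}$. Let $R_+=(x_1,\dots,x_n)$, and let $Q$ be the fraction field of $R$.

An *inversion* of $w$ is a pair of strands $a<b$ with $w^{-1}(a)>w^{-1}(b)$, taken modulo simultaneous translation by $n$. Its *root* is $x_a-x_b$. Let $d_w$ be the product of the roots of the inversions of $w$.

Translations act trivially on $R$, so we use Abe's category of Soergel bimodules [Ab]. An object $B$ comes with a decomposition $B\otimes_RQ=\bigoplus_wB_Q^w$. Let $B^w$ be the projection of $B$ to $B_Q^w$, and put $B_w=B\cap B_Q^w$. Let $B^{[w]}\subset B^w$ be the projection of the part of $B$ supported on $\{y:y\le w\}$. The indecomposable objects are the shifts of objects $B(w)$, $w\in W_n$. We use three facts.

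**(H1)** The module $B^w$ is graded free, and $B_w=d_wB^{[w]}$ [Ab, §§3.4–3.5].

**(H2)** If $\Bbbk$ is a field, the number of shifts of $B(w)$ in a decomposition of $B$ is the rank of the map $\Bbbk\otimes_RB^{[w]}\to\Bbbk\otimes_RB^w$.

Indeed, this rank is additive and equals $1$ for $B(w)$. If it is nonzero for an indecomposable $B$, then some homogeneous element of $B^{[w]}$ belongs to a basis of $B^w$. By [Ab, §§3.4–3.5], all $R$-linear maps $B(w)^w\to B^{[w]}$ and $B^w\to B(w)^w$ lift to morphisms. Up to shift, we get a composite $B(w)\to B\to B(w)$ that is the identity on $B(w)^w$. It is invertible because $\operatorname{End}B(w)$ is local.

**(H3)** The characters of the $B(w)$ form the Kazhdan–Lusztig basis over $\mathbb Q_p$ and the $p$-canonical basis over $\mathbb F_p$. Each $p$-canonical element is a nonnegative combination of Kazhdan–Lusztig elements; see [Ab, §5], [JW] and [EH, §2.5]. In the antispherical module, the elements indexed by non-dominant $w$ vanish, and the others form bases. For $p>n\ge3$ and $w$ dominant, their standard coefficients at $v=1$ are the Weyl multiplicities in $T_q(w\cdot0)$ [So1] and in $T(w\cdot0)$ [RW, AMRW], respectively.

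### 2.2. Data

A *datum* $D$ of *rank* $n$ and *length* $l$ consists of:

- a word $(s_{j_1},\dots,s_{j_l})$ in $W_n$;
- a partition of $\mathbb Z$ into finite intervals, called *blocks*, invariant under translation by $n$;
- a coset $X\in W_n/W_I$, where $W_I$ is the finite parabolic subgroup preserving every block.

For $e\in\{0,1\}^l$ put $w_k(e)=s_{j_1}^{e_1}\cdots s_{j_k}^{e_k}$. We require that $\Omega=\{e:w_l(e)\in X\}$ be nonempty.

We use two *types* of data. A datum is *finite* if its letters and $X$ lie in $S_n$. It is *dominant* if every element of $X$ is dominant.

The set of strands in a given block is the same for all $w\in X$. Let $d_X$ be the product of the roots of the inversions between different blocks. This does not depend on $w\in X$. Put
$$E(e)=\prod_{k=1}^l w_k(e)(x_{j_k}-x_{j_k+1}),\qquad \eta(e)=E(e)/d_X .$$
A global sign in $\eta$ will not matter.

Let $A$ be the $R$-algebra of functions $\Omega\to R$ generated by the functions $e\mapsto w_k(e)(x_j)$, for all $k$ and $j$. For functions $f,g:\Omega\to Q$ define
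$$\langle f,g\rangle=\sum_{e\in\Omega}\frac{f(e)g(e)}{\eta(e)},\qquad A^\vee=\{f:\langle f,A\rangle\subset R\}.$$

**Lemma 2.1.** *Let $z$ be the longest element of $X$. Let $B_0$ be the Bott–Samelson bimodule of the word, and put $B=B_0\otimes_{R^{W_I}}R$. Then $B$ is a Soergel bimodule, $B^z=A$ and $B^{[z]}=A^\vee$. In particular, $A$ is free of rank $|\Omega|$ and $A^\vee\subset A$.*

*Proof.* We ignore grading shifts. Send $f_0\otimes\dots\otimes f_l$ to the function $e\mapsto\prod_k w_k(e)(f_k)$. This identifies $B_0$ with a ring of functions on $\{0,1\}^l$. The trace $f\mapsto\sum_ef(e)/E(e)$ is the iterated Demazure operator, so it defines a perfect $R$-valued pairing on $B_0$.

In type $A$, the extension $R^{W_I}\subset R$ is Frobenius over any coefficient ring. Its trace is $f\mapsto\sum_{u\in W_I}u(f/\pi)$, where $\pi$ is the product of the positive roots of $W_I$. The natural map from $R\otimes_{R^{W_I}}R$ to the Bott–Samelson bimodule of a reduced word for the longest element of $W_I$ preserves traces. It is therefore split by its adjoint. Thus $B$ is a Soergel bimodule.

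Now $B$ is a ring of functions of pairs $(e,u)$ with $u\in W_I$. It has a perfect pairing with denominators $E(e)\cdot w_l(e)u(\pi)$. The component $B_Q^z$ corresponds to the pairs with $w_l(e)u=z$, and these are indexed by $\Omega$. Hence $B^z=A$. By perfectness, $B_z$ is the dual lattice of $A$ for the denominators $E(e)z(\pi)$. Since $d_z=\pm d_Xz(\pi)$, (H1) gives $B^{[z]}=A^\vee$. ∎

From now on $\Bbbk=\mathcal O$ unless stated otherwise. Put
$$\bar A=A/R_+A,\qquad M(D)=\operatorname{im}(A^\vee\to\bar A).$$
Call $D$ *bad* if $\bar A/M(D)$ has nonzero torsion.

**Proposition 2.2.** *Let $D$ be a bad datum of rank $n$ and length $l$.*

1. *If $D$ is finite, then $p$ is a torsion prime for $SL_n$.*
2. *If $D$ is dominant and $p>n\ge3$, then $\operatorname{ch}T(\lambda)\ne\operatorname{ch}T_q(\lambda)$ for some $\lambda$ with $\|\lambda\|\le p(l+n^2)$.*

*Proof.* A basis of $A$ over $\mathcal O[x_1,\dots,x_n]$ specializes to a generating set over $\mathbb F_p$ and over $\mathbb Q_p$. It is again a basis, since the rank is $|\Omega|$ in each case. In this basis and its dual, the inclusion $A^\vee\subset A$ is given by the inverse of the Gram matrix. So this inclusion commutes with both specializations.

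By (H2) and Lemma 2.1, badness therefore means that $B(z)$ has different multiplicities in $B$ over $\mathbb F_p$ and over $\mathbb Q_p$. The character of $B$ is the same over both fields. This proves (1).

In (2), $z$ is dominant. So some dominant $w$ occurring in $B$ has different $p$-canonical and Kazhdan–Lusztig elements in the antispherical module. By positivity they still differ at $v=1$. Take $\lambda=w\cdot0$ and use (H3). Finally, $\|\lambda\|<p(\ell(w)+1)$ and $\ell(w)\le l+\binom n2$. ∎

A block $J=[a,b]$ has two *ports*, namely the elements of $A$ given by
$$\mathsf l_J(e)=w_l(e)(x_a),\qquad \mathsf r_J(e)=-w_l(e)(x_b).$$
They act on $M(D)$. Symmetric functions of the variables of a block are constant on $\Omega$. So, in $\bar A$, the ports of a block of size one vanish. The two ports of a block of size two coincide and have square zero. We call their common value a *register*.

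Reduction modulo $R_+$ gives a symmetric $\mathcal O$-valued form on $M(D)$, for which the ports are self-adjoint. Hence a submodule on which this form is unimodular is a direct summand.

## 3. The gluing theorem

**Theorem 3.1.** *Let $D_1,D_2$ be data of the same type, with ranks $n_1,n_2$ and lengths $l_1,l_2$. Let $J_1<\dots<J_k$ be blocks of $D_1$ lying within $n_1$ consecutive positions, and within $[1,n_1]$ in the finite case. Let $J'_1<\dots<J'_k$ be such blocks of $D_2$. Here $k\ge0$. Put*
$$\kappa=\prod_{i=1}^k(\mathsf r_{J_i}\otimes1+1\otimes\mathsf l_{J'_i}).$$
*There is a datum $D$ of the same type, of rank $n=n_1+n_2$ and length $O_n(l_1+l_2+1)$, whose blocks correspond to those of $D_1$ and $D_2$, such that*
$$\bar A(D)=\bar A(D_1)\otimes\bar A(D_2),\qquad M(D)=\kappa\cdot\bigl(M(D_1)\otimes M(D_2)\bigr).$$
*These identifications respect all ports.*

*Proof.* **Step 1: colours.** Colour the strands $1,\dots,n$ as follows, and extend periodically. In the finite case, the first $n_1$ are red and the rest are blue. In the dominant case, the first $n_2$ are blue and the rest are red. Number the strands of each colour increasingly by $\mathbb Z$, so that those in $[1,n]$ get the numbers $1,2,\dots$. This identifies $R$ with $R_1\otimes R_2$.

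For $w\in W_n$, call the positions occupied by red strands the *red slots*. There is a unique increasing numbering of them by $\mathbb Z$ for which the map $w^{\rm red}$, from slot numbers to strand numbers, lies in $W_{n_1}$. Define the blue slots and $w^{\rm blue}\in W_{n_2}$ in the same way.

Let $b(i)$ be the number of the last blue slot before red slot $i$. We call $b$ the *arrangement* of $w$. It is weakly increasing and satisfies $b(i+n_1)=b(i)+n_2$. Red slot $i$ is at position $i+b(i)$.

A letter acting on two positions of the same colour fixes $b$, and multiplies $w^{\rm red}$ or $w^{\rm blue}$ by a simple reflection. A letter acting on different colours fixes $w^{\rm red}$ and $w^{\rm blue}$, and changes one value of $b$ per period by $\pm1$. A *transport* is such a move with change $+1$: a red slot passes to the right of a blue slot.

If $b\le b'$ pointwise, then $b'$ can be reached from $b$ by transports. To see this, choose $i$ with $b(i)<b'(i)$, raise $b$ at the largest $i'$ with $b(i')=b(i)$, and repeat.

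**Step 2: the word.** We build the word together with a *schedule* of arrangements, starting from that of the identity. Initially each colour forms one clump per period.

First run through the word of $D_1$, writing one *internal* letter for each letter $s_i$. The internal letter acts on red slots $i$ and $i+1$. If the blue clump separates these slots, first insert $n_2$ transport letters that move slot $i$ through the clump. Then run through the word of $D_2$ in the same way. When the red clump separates blue slots $i$ and $i+1$, move blue slot $i+1$ leftwards through it.

Next choose one period of red blocks containing the $J_i$ and one period of blue blocks containing the $J'_i$. Interleave them so that $J_i$ immediately precedes $J'_i$ for every $i$, and extend periodically. This defines an arrangement $b^*$.

In the dominant case, add to $b^*$ the least multiple of $n_2$ that makes it at least the current arrangement. This only replaces the $J_i'$ by translates. In the finite case, use the periods $[1,n_1]$ and $[1,n_2]$. No transport has yet occurred in that case, and $0\le b^*\le n_2$ on $[1,n_1]$.

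Reach $b^*$ by $O_n(1)$ transport letters. Finally append $k$ *touch* letters. The $i$-th acts on the last position of $J_i$ and the first position of $J'_i$. These $k$ pairs of positions are disjoint modulo $n$. In the finite case, no letter of the word is $s_0$.

The blocks of $D$ are the red and blue blocks in the arrangement $b^*$. Let $X$ consist of the $w$ with arrangement $b^*$, $w^{\rm red}\in X_1$ and $w^{\rm blue}\in X_2$. This is a coset of $W_I$.

**Step 3: the subexpressions.** Before the touch letters, the arrangement of any subexpression is at all times pointwise at most the scheduled one. A first violation would require a letter $s_j$ moving red slot $i$ from $j$ to $j+1$, while the scheduled slot $i$ is also at $j$. Then slot $i+1$ is at a position at least $j+2$, and so is the scheduled slot $i+1$. Thus position $j+1$ is blue in the schedule. The letter is therefore a transport letter, and it moves the scheduled slot too. So there is no violation.

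Now let $e\in\Omega$. It uses no touch letter, because undoing the touch letters it uses would give an arrangement exceeding $b^*$. We continue backwards through the word.

- If $e$ is on schedule after an internal letter, then that letter acts on one colour. So $e$ was on schedule before it.
- If $e$ is on schedule after a transport letter, then it uses that letter, since otherwise it would have been ahead of schedule before it.

Hence $e$ uses every transport letter and no touch letter. Its internal letters form an arbitrary pair $(e_1,e_2)\in\Omega_1\times\Omega_2$. Under this bijection, the generators of $A$ are those of $A_1$ and $A_2$. Therefore $A=A_1\otimes A_2$.

Along $e\in\Omega$, red strands pass blue strands only rightwards. In the dominant case, the red strands of $[1,n]$ therefore remain to the right of the blue strands of $[1,n]$. Since $X_1$ and $X_2$ are dominant, so is $X$.

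**Step 4: the denominators.** The internal letters contribute $E(e_1)E(e_2)$ to $E(e)$. The touch letters contribute $(-1)^k\kappa(e)$. Each transport letter creates one red–blue inversion and contributes minus its root. No such inversion is ever undone. So, up to a global sign, the transport letters contribute $d_X/(d_{X_1}d_{X_2})$.

Thus $\eta=\pm\eta_1\eta_2\kappa$, and $A^\vee=\kappa(A_1^\vee\otimes A_2^\vee)$. Reducing modulo $R_+$ finishes the proof. ∎

**Corollary 3.2.** *Let $N_i$ be a direct summand of $M(D_i)$ as a module over some set of ports, including those used in $\kappa$. Then $\kappa(N_1\otimes N_2)$ is a direct summand of $M(D)$ over the same ports. If the cokernel of $\kappa$ on $N_1\otimes N_2$ has torsion, then $D$ is bad.*

*Proof.* The first claim is immediate. The cokernel in the second claim is a summand of $(M(D_1)\otimes M(D_2))/M(D)$, which embeds in $\bar A/M(D)$. ∎

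## 4. Linear operations

Everything in this section applies to either type of data.

**Lemma 4.1.** *For each $k\ge1$ there is a datum of rank $k$ with a block $J$ of size $k$, such that $\mathcal O[h]/(h^k)$ is a summand of $M(D)$ over the port $h=\mathsf l_J$.*

*Proof.* In the finite case take $X=S_k$ and the word $(s_{k-1},\dots,s_1)$. All subexpressions lie in $\Omega$ and $d_X=1$, so $A^\vee=A$. We have $h^k=0$ in $\bar A$, and
$$\langle1,h^{k-1}\rangle=\partial_{k-1}\cdots\partial_1(x_1^{k-1})=1.$$
So the form is unimodular on the span of $1,h,\dots,h^{k-1}$.

In the dominant case choose integers $c_1<\dots<c_k$ with sum zero, and put
$$X=\{w:w^{-1}(i)\in kc_i+[1,k]\text{ for }1\le i\le k\}.$$
Prefix the previous word with a reduced word for the minimal element $x$ of $X$. Every $e\in\Omega$ uses the whole prefix, which contributes $\pm d_X$ to $E(e)$. So we recover the finite case with the variables permuted by $x$. ∎

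In particular, gluing with the datum of rank one and $\kappa=1$ raises the rank of a bad datum by one and keeps it bad.

A module $N$ over $\mathcal O[t_1,\dots,t_m]/(t_i^2)$ is *realized in rank $n$* if it is a summand of $M(D)$ for a datum $D$ of rank $n$. Here the $t_i$ must act as the registers of blocks that are distinct modulo translation. The *cost* of an operation on realized modules is the increase in rank.

Forgetting registers and passing to summands cost nothing. Tensor products are realized by gluing with $\kappa=1$. In particular, adding a *fresh* register, that is, passing to $N\otimes\mathcal O[h]/(h^2)$, costs $2$.

We will often use the following identity. If $\tau$ is a module endomorphism of $N$ with $\tau^2=0$, then
$$(h+\tau)\bigl(N\otimes\mathcal O[h]/(h^2)\bigr)\cong N,\quad\text{with $h$ acting as }\tau. \tag{4.1}$$
The isomorphism from right to left is $f\mapsto(h+\tau)f$.

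**Proposition 4.2 (cutting).** *Let $t_1,\dots,t_k$ be distinct registers of a realized module $N$, and assume $p>k$. Then $(t_1+\dots+t_k)N$ is realized at cost $3k$.*

*Proof.* Put $\Lambda=\mathcal O[t'_1,\dots,t'_k]/(t_i'^2)$ and $\tau=\sum t'_i$. Glue $k$ fresh registers, one at a time, to the port $h$ of Lemma 4.1. This realizes, in rank $3k$, the image on $\Lambda[h]/(h^k)$ of
$$\prod_{i=1}^k(h+t'_i)=\tau\sum_{j=1}^k\frac{h^{k-j}\tau^{j-1}}{j!}.$$
The matrix over $\Lambda$ of multiplication by the last sum has an entry equal to $1$. Row and column operations therefore show that this image has $\tau\Lambda$ as a summand over $\Lambda$.

Glue $N$ to $\tau\Lambda$ with $\kappa=\prod(t_i+t'_i)$. The order of the blocks is no obstacle, because $\tau$ is symmetric. By (4.1), the result $\tau\kappa(N\otimes\Lambda)$ is isomorphic to $(t_1+\dots+t_k)N$. ∎

A *state* is a tuple of commuting square matrices $T_1=1,T_2,\dots,T_m$ over $\mathbb Z_{(p)}$, all of whose complex eigenvalues are positive real numbers. If they act on $V=\mathcal O^d$, the *module of the state* is
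$$V\otimes\mathcal O[\omega]/(\omega^2),\qquad t_i=T_i\omega .$$
We say that real numbers $\delta_1,\dots,\delta_m$ are *computed in rank $n$* if they form a joint eigenvalue of a state whose module is realized in rank $n$. The number $1$ is computed in rank $2$. Computed numbers are integral over $\mathbb Z_{(p)}$.

**Lemma 4.3.** *Suppose that $\delta_1,\dots,\delta_m$ have been computed.*

1. *One can adjoin $\delta_i+\delta_j$, or a copy of $\delta_i$, at cost $O(1)$.*
2. *For positive integers $a,b$ with $p\nmid b$, one can adjoin $a\delta_i/b$ at cost $O(1+\log ab)$.*
3. *If some $\delta_i$ is not a unit in the integral closure of $\mathbb Z_{(p)}$, one obtains a bad datum at cost $1$.*

*Proof.* Let $h$ be a fresh register. By (4.1), cutting by $h+t$ copies a register $t$. If $tt'=0$, cutting by $h+t+t'$ adjoins $t+t'$. This proves (1).

By repeated doubling and addition, we can adjoin $at$ for any register $t$ at cost $O(1+\log a)$. For (2), take a fresh register $h$, adjoin $bh$ and $at_i$, and cut by $bh+at_i$. Then forget the auxiliary registers.

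In (3), $\det T_i$ is nonzero and divisible by $p$. So the cokernel of $t_i$ has torsion. Glue the block of $t_i$ to the datum of rank one, and apply Corollary 3.2 with $\kappa=t_i$. ∎

## 5. Proof of Theorem A

The affine input comes from a spiral word.

**Proposition 5.1.** *Let $L\ge1$ with $p\nmid L$. There is a dominant datum of rank $3$ and length $2L+2$, with a block of size $3$, such that $M(D)$ has the following summand over the two ports:*
$$\mathcal O[\omega]/(\omega^2),\qquad\mathsf l=L\omega,\quad\mathsf r=(L+1)\omega .$$

*Proof.* Put $m=2L+2$. Define $c_{-1}=1$, $c_0=2$ and $c_{j+2}=c_j+3$. Take the word $(s_3,s_4,\dots,s_{m+2})$, the block $J=[m,m+2]$, and
$$X=\{w:w(J)=\{3,c_{m-2},c_{m-1}\}\}.$$
For $w\in X$, the strands $1,2,3$ lie in $J-3(L+1)$, $J-3L$ and $J$, respectively. So $X$ is dominant.

**The set $\Omega$.** At time $j$, record the strands in positions $j+1,j+2,j+3$. The initial triple is $(1,2,3)$. A letter changes $(a,a',a'')$ to $(a',a+3,a'')$ if it is used, and to $(a',a'',a+3)$ if it is not. Its factor in $E(e)$ is $x_i-x_{i'}$, where $i,i'$ are the last two entries of the new triple. If the final triple is $(a,a',a'')$, then $J$ contains $a''-3,a,a'$, in that order.

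Follow the entry divisible by $3$. For $e\in\Omega$, it must end as a $3$ in one of the first two places, or as a $6$ in the third. So $e$ consists of ones except for a single pattern $000$ or $010$, possibly truncated by the end of the word. Call these sequences $P_k$ and $Q_k$, respectively, when the pattern starts at step $k$. Thus $Q_m=P_m$. Their triples are as follows.

| time | $P_k$ | $Q_k$ |
|---|---|---|
| $j<k$ | $(c_{j-1},c_j,3)$ | $(c_{j-1},c_j,3)$ |
| $k$ | $(c_{k-1},3,c_k)$ | $(c_{k-1},3,c_k)$ |
| $k+1$ | $(3,c_k,c_{k+1})$ | $(3,c_{k+1},c_k)$ |
| $j\ge k+2$, $j-k$ even | $(c_{j-2},c_{j-1},6)$ | $(c_{j-1},c_{j-2},6)$ |
| $j\ge k+2$, $j-k$ odd | $(c_{j-2},c_{j-1},6)$ | $(c_{j-3},c_j,6)$ |

Hence $\Omega=\{P_1,\dots,P_m\}\cup\{Q_2,Q_4,\dots,Q_{m-2}\}$.

Put $\alpha=x_2-x_3$, $\beta=x_1-x_3$ and $\gamma=\beta-\alpha$. Let $\nu_j=x_{c_j}-x_3$, which is $\alpha$ for even $j$ and $\beta$ for odd $j$. The minimal element of $X$ is the product of the first $m-3$ letters, so $d_X=\pm\nu_1\cdots\nu_{m-3}$. Taking the plus sign, the table gives, for $k<m$,
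$$\eta(P_k)=(-1)^k\alpha\beta\gamma,\qquad\eta(Q_k)=-\alpha^2\gamma\ \ (k\text{ even}),\qquad\eta(P_m)=-\alpha^2\beta .$$

Modulo one of $\alpha,\beta,\gamma$, two of the three variables are identified. The values of the generators of $A$ then depend only on the place of the third variable in each triple. So the table shows that every $g\in A$ satisfies
$$g(P_k)\equiv g(P_{k+1})\pmod{\nu_k},$$
and, for even $k$,
$$g(P_k)\equiv g(Q_k)\pmod\gamma,\qquad g(Q_k)\equiv g(Q_{k+2})\pmod\alpha .$$

**Elements of $A^\vee$.** For $k=2,4,\dots,m-2$, let $f_k$ take the values
$$\alpha,\ \beta,\ \gamma,\ -\alpha,\ -\alpha\qquad\text{at}\qquad Q_k,\ P_k,\ P_{k+1},\ P_{k+2},\ Q_{k+2},$$
and vanish elsewhere. The last two points coincide when $k=m-2$. In all cases,
$$\alpha\beta\gamma\,\langle f_k,g\rangle=\beta\bigl(g(P_k)-g(Q_k)+g(Q_{k+2})\bigr)-\gamma\,g(P_{k+1})-\alpha\,g(P_{k+2}).$$
By the congruences, the right side is divisible by each of $\alpha,\beta,\gamma$. So $f_k\in A^\vee$.

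Put $f=\sum_{j=1}^Ljf_{2j}$. Then $f(Q_k)=\alpha$ for even $k<m$, while $f(P_{m-1})=L\gamma$ and $f(P_m)=-L\alpha$.

**The ports.** Put $\mathsf l'=\mathsf l-x_3$ and $\mathsf r'=\mathsf r+x_1$. The function $\mathsf l'$ equals $\alpha$ at $P_{m-1}$ and $P_m$, and vanishes elsewhere. The function $\mathsf r'$ equals $\gamma$ at each $Q_k$ with $k<m$, equals $\beta$ at $P_m$, and vanishes elsewhere.

Let $\theta=-\mathsf l'\mathsf r'$. It is supported at $P_m$, with value $-\alpha\beta$. Comparing values gives
$$\mathsf l'f=L\gamma\,\mathsf l'+L\theta,\qquad \mathsf r'f=\alpha\,\mathsf r'+(L+1)\theta,\qquad \mathsf l'\theta=\alpha\theta,\qquad\mathsf r'\theta=\beta\theta .$$
So in $\bar A$ we have $\mathsf lf=L\theta$, $\mathsf rf=(L+1)\theta$ and $\mathsf l\theta=\mathsf r\theta=0$. In particular, $\theta\in M(D)$.

Finally $\langle f,\theta\rangle=-L$, while $\langle f,f\rangle$ and $\langle\theta,\theta\rangle$ vanish in $\mathcal O$ for degree reasons. Thus $f$ and $\theta$ span a unimodular submodule, which is the required summand. ∎

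*Proof of Theorem A(1).* We may assume $\varepsilon<1/4$. Weil's bound for Kloosterman sums has the following standard consequence [Sh2]. For $c\not\equiv0$, and two intervals of $H<p$ consecutive residues, the congruence $xy\equiv c\pmod p$ has
$$H^2/p+O(p^{1/2}\log^2p)$$
solutions with $x$ and $y$ in those intervals. So for large $p$ there are $1\le L,L'\le p^{3/4+\varepsilon/2}$ with $(L+\frac12)(L'+\frac12)\equiv\frac14$. Equivalently,
$$p\mid 2LL'+L+L' .$$

Glue a fresh register to the left port of the spiral for $L$. By (4.1), this gives a datum of rank $5$ with a summand $\mathcal O[\omega]/(\omega^2)$. The right ports of its two blocks act as $L\omega$ and $(L+1)\omega$.

Glue a fresh register to the right port of the spiral for $L'$. This gives a second datum of rank $5$. The left ports of its two blocks act on a summand $\mathcal O[\omega']/(\omega'^2)$ as $L'\omega'$ and $(L'+1)\omega'$.

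Glue these two data along both blocks. Each datum has two blocks per period, so we may list them in either order. We choose the order that gives
$$\kappa=(L\omega+L'\omega')\bigl((L+1)\omega+(L'+1)\omega'\bigr)=(2LL'+L+L')\,\omega\omega' .$$
The cokernel of $\kappa$ has torsion. So we have a bad dominant datum of rank $10$ and length $O(L+L')$. Raise its rank to $n$ and apply Proposition 2.2(2). ∎

*Proof of Theorem A(2).* We may assume $\varepsilon<1$. Shparlinski [Sh1] proved that there is $k_0=k_0(\varepsilon)$ such that, for large $p$, every residue modulo $p$ is a sum of at most $k_0$ reciprocals of integers in $[1,p^{\varepsilon/2}]$. Choose $L_1,\dots,L_k$ in this range, with $k\le k_0$ and $\sum1/L_i\equiv-k_0$.

Gluing a fresh register to each port of a spiral realizes the registers $L\omega'$ and $(L+1)\omega'$ in rank $7$. Tensor this module with that of any state, and cut by $\omega+L\omega'$. By (4.1), this adjoins the number $1+1/L$ at cost $O(1)$.

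We can therefore compute
$$(k_0-k)+\sum_{i=1}^k\Bigl(1+\frac1{L_i}\Bigr)$$
in rank $O(k_0)$. This positive rational number is divisible by $p$, so Lemma 4.3(3) gives a bad dominant datum. The number of gluings is bounded in terms of $\varepsilon$, so its length is $O_\varepsilon(p^{\varepsilon/2})$. Raise its rank to $n$ and apply Proposition 2.2(2). ∎

## 6. Extracting eigenvalues

From now on all data are finite. For $r\ge2$ and $u=(u_1,\dots,u_r)$, put
$$\sigma=\frac{u_1+\dots+u_r}{r+1},\qquad q_0=|u|^2-\sigma^2,\qquad q_i=q_0+4\sigma u_i+2(r-2)u_i^2\quad(1\le i\le r).$$
We identify quadratic forms with symmetric matrices.

All these forms are positive definite over $\mathbb R$. Indeed $\sigma^2\le|u|^2/4$, and for $r\ge3$ completing the square gives $q_i\ge|u|^2-3\sigma^2$. For $r=2$, put $d=(u_1-u_2)/2$. Then
$$q_0=\tfrac72\sigma^2+2d^2,\qquad q_1,q_2=\tfrac{19}2\sigma^2+2d^2\pm4\sigma d. \tag{6.1}$$

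**Proposition 6.1.** *Let $p>r+4$. Let $q=\sum_{i=0}^rc_iq_i$ with $c_i\in\{0,1,2,3\}$, and assume that $q$ is nondegenerate modulo $p$. Let $\delta_0,\dots,\delta_r$ be among the computed numbers. Then any root $\lambda$ of*
$$\det\Bigl(\lambda q-\sum_{i=0}^r\delta_iq_i\Bigr)=0$$
*can be adjoined at cost $O(r)$.*

*Proof.* Let $N$ be the module of the state. Relabel so that $T_i\omega$ is the register of $\delta_i$. Add fresh registers $h,y_1,\dots,y_r,t,t'$, and adjoin $2h$ and $3h$. Put
$$H=t+t',\qquad Y_0=H+y_1+\dots+y_r,\qquad Y_i=H+y_i\quad(1\le i\le r).$$
Cut successively by the factors of
$$\Theta=\prod_{i=0}^r(Y_i+c_ih+T_i\omega).$$
One factor has at most $r+4$ terms and the others have at most five. So the total cost is $O(r)$.

As an $\mathcal O[H]$-module, $\mathcal O[t,t']/(t^2,t'^2)$ has the summand $\mathcal O[H]/(H^3)$. Keep only $h$ and the registers of $N$. We have then realized $\Theta(\Gamma\otimes N')$, where
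$$\Gamma=\mathcal O[H,y_1,\dots,y_r]/(H^3,y_i^2),\qquad N'=N\otimes\mathcal O[h]/(h^2).$$
Let $\int$ denote the coefficient of $H^2y_1\cdots y_r$. It defines a perfect pairing on $\Gamma$.

**Some integrals.** For a linear form $f\in\Gamma$, let $s(f)$ be the sum of all its coefficients and $f_j$ the coefficient of $y_j$. Suppose $f$ and $g$ involve only $H$ and the $y_j$ with $j\in S$. Checking on monomials shows that the coefficient of $H^2\prod_{j\in S}y_j$ in $fg\prod_{j\in S}Y_j$ is
$$(f,g)=s(f)s(g)-\sum_{j\in S}f_jg_j .$$
In particular, $\int f\prod_{i=0}^rY_i=(r+1)s(f)-\sum f_j$. This functional takes the unit value $r+1$ at $H$. Its kernel $U$ is identified with $\mathcal O^r$ by the coordinates $u_j$, and $s(u)=\sigma$ on $U$. We claim that
$$\int u^2\prod_{j\ne i}Y_j=-q_i(u)\qquad(u\in U,\ 0\le i\le r). \tag{6.2}$$
For $i=0$ this is the formula for $(u,u)$. For $i\ge1$, write $u=u'+u_iy_i$ and $Y_0=Y'+y_i$. The integral is $(u',u')+2u_i(Y',u')$, and
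$$(u',u')=(\sigma-u_i)^2-|u|^2+u_i^2,\qquad (Y',u')=-\sigma-(r-1)u_i .$$
This proves (6.2).

**Splitting off a summand.** Let $\mathcal C$ be the commutative ring generated over $\mathcal O$ by $\omega$, $h$ and the matrices of the state. Grade it by the degree in $\omega$ and $h$, so that it vanishes above degree $2$. Choose a homogeneous basis of $\Gamma$ consisting of $1$, $H$, a basis of $U$, and elements of degree at least $2$.

With respect to this basis and its dual, multiplication by $\Theta$ is the matrix $G_{f,g}=\int\Theta fg$ over $\mathcal C$. The entry $G_{f,g}$ is homogeneous of degree $\deg f+\deg g-1$. Row and column operations over $\mathcal C$ do not change the isomorphism class of the image.

The block of $G$ indexed by $1,H$ is
$$\begin{pmatrix}0&r+1\\ r+1&*\end{pmatrix},$$
which is invertible. Clear its rows and columns. This preserves the degrees of the remaining entries. It does not change the block indexed by $U$, because $G_{1,u}=0$ for $u\in U$ and the inverse of the displayed matrix has lower right entry zero. By (6.2), the block indexed by $U$ is
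$$-q\,(h+T'\omega),\qquad\text{where }T'=\sum_{i=0}^r(q^{-1}q_i)\otimes T_i .$$
The other entries in its rows and columns have degree at least $2$. They are therefore multiples of $\omega h=\omega(h+T'\omega)$, and can be cleared as well.

So $(h+T'\omega)(U\otimes N')$ is a summand of the image. By (4.1), it is isomorphic to $U\otimes N$, with $h$ acting as $T'\omega$.

The matrix $T'$ has entries in $\mathbb Z_{(p)}$ and commutes with the old matrices. Triangularize the old matrices simultaneously over $\mathbb C$. The new joint eigenvalues are then seen to be the old ones, each extended by a root of the corresponding determinant. These roots are positive real numbers, since the $q_i$ are positive definite. So we again have a state. ∎

## 7. Proof of Theorem B

Let $p$ be large and put $K=\lceil(20\log p)^{1/4}\rceil$. Every nonzero integer of size $K^{O(1)}$ is prime to $p$.

Let $\mathcal P$ be the set of primes in $[1.1K^4,1.2K^4]$, and let $\Pi$ be their product. Put $r=8000|\mathcal P|$. By the prime number theorem,
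$$\Pi>p,\qquad r\asymp\frac{K^4}{\log K}\asymp\frac{\log p}{\log\log p}.$$
Put $D_j=K^j(K+1)^{3-j}$ for $0\le j\le3$.

**Lemma 7.1.** *Every residue modulo $p$ can be written as $\sum_{i=1}^r1/\beta_i$, where each $\beta_i$ lies in $[1,5/4]$ and has the form*
$$\frac{P}{(K+a)D_j},\qquad P\in\mathcal P,\quad 0\le j\le3,\quad a\in\mathbb Z,\quad|a|\le K/50 .$$

*Proof.* For large $K$, all such fractions lie in $[1,5/4]$.

Let $0\le m<\Pi$. By the Chinese remainder theorem, $m/\Pi\equiv\sum_Pw_P/P$ modulo $\mathbb Z$, with $0\le w_P<P$. Subtracting $P$ from $w_P$ for a suitable number of primes $P$ gives equality, with $|w_P|\le P$.

Write $w_P=\sum_{i=0}^3d_iK^i$ with $|d_i|\le2K$. Expanding $K^i=K^i\bigl((K+1)-K\bigr)^{3-i}$ gives
$$w_P=\sum_{j=0}^3c_{P,j}D_j,\qquad|c_{P,j}|\le24K.$$
Write each $c_{P,j}$ as a sum of $2000$ integers $a$ with $|a|\le K/50$. The resulting $r$ fractions satisfy
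$$\sum_i\frac1{\beta_i}=\frac m\Pi+2000K\sum_{P,j}\frac{D_j}P .$$
The last term does not depend on $m$. Since $\Pi>p$ and $p\nmid\Pi$, every residue occurs. ∎

We now build a quadratic form whose determinant involves this sum. Put $v_i=u_i+\sigma/(r-2)$. Direct expansion gives
$$2(r-2)v_i^2=q_i-q_0+\frac{2\sigma^2}{r-2},\qquad\sum_{i=1}^rq_i=(3r-4)q_0+6r\sigma^2,\qquad\sum_{i=1}^rv_i=\frac{r^2-2}{r-2}\,\sigma. \tag{7.1}$$
Set
$$\mu=\frac{r-2}{2r-2},\qquad g=\frac{r(3r^2-4r-2)}{2(r-1)(r^2-2)^2}.$$
The last two identities in (7.1) give
$$\mu\Bigl(rq_0+\sum_{i=1}^rq_i\Bigr)=2(r-2)\Bigl(|v|^2-g\bigl(\textstyle\sum v_i\bigr)^2\Bigr). \tag{7.2}$$

The number $g$ is a $p$-adic unit. By Lemma 7.1, choose the $\beta_i$ so that $\sum1/\beta_i\equiv1/g\pmod p$. Put $Z=\sum(\beta_i-1)$, so that $0\le Z\le r/4$. Define
$$\delta_*=\mu+\frac Z{3r(r-2)},\qquad\delta_i=\beta_i-1+\delta_*\quad(1\le i\le r),\qquad\delta_0=\mu r-Z-\frac{(3r-4)Z}{3r(r-2)} .$$
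These numbers are positive for large $r$, since $\mu\to1/2$. By (7.1) and (7.2),
$$F:=\sum_{i=0}^r\delta_iq_i=2(r-2)\Bigl(\sum_i\beta_iv_i^2-g\bigl(\textstyle\sum v_i\bigr)^2\Bigr).$$
The change of variables from $u$ to $v$ is invertible over $\mathbb Z_{(p)}$. In the variables $v$, the form in parentheses has determinant
$$\Bigl(\prod_i\beta_i\Bigr)\Bigl(1-g\sum_i\frac1{\beta_i}\Bigr)\equiv0\pmod p .$$
On the other hand, $\det q_0=(r^2+r+1)/(r+1)^2$ is a unit. So some root of $\det(\lambda q_0-F)$ is a nonunit in the integral closure of $\mathbb Z_{(p)}$.

It remains to compute $\delta_0,\dots,\delta_r$ at total cost $O(r)$. Each $\beta_i-1$ lies in $[0,1)$ and has denominator $k_1k_2k_3k_4$, where $k_1,k_2,k_3\in\{K,K+1\}$ and $k_4\le2K$. Its mixed radix expansion writes it as a sum of at most four numbers
$$\frac d{k_1\cdots k_j},\qquad1\le d\le2K,\quad1\le j\le4 .$$
There are only $O(K^2)$ such numbers. By Lemma 4.3(2), we can compute all of them once, at total cost $O(K^2\log K)$.

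The denominator of $Z$ divides $(2K)!\,K^3(K+1)^3$. So $\delta_*$ and $\delta_0$ can be computed from $1$ at cost $O(K\log K)$. Each remaining $\delta_i$ then costs $O(1)$. The total cost is $O(K^2\log K+r)=O(r)$.

Proposition 6.1 with $q=q_0$, followed by Lemma 4.3(3), gives a bad finite datum of rank $O(r)$. Proposition 2.2(1) proves the first assertion of Theorem B. The second follows because $C\log p/\log\log p\le n$ when $n<p\le n^{cn}$, provided $c$ is small and $n$ is large. ∎

## 8. Proof of Theorem C

Let $p\ge7$. Say that a real number $x$ is *held with offset $S$* if both $S+x$ and $S-x$ have been computed. Then $S$ itself can be adjoined at cost $O(1)$.

**Lemma 8.1.** *There is an even positive integer $a_0$, independent of $p$, with the following property. If $x$ and $y$ are held with offset $S$, then $\sqrt{x^2+y^2}$ can be held with offset $a_0S$ at cost $O(1)$.*

*Proof.* Take $r=2$ and $\xi=2\sigma$. By (6.1),
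$$q:=2q_0+3q_1+3q_2=16(\xi^2+d^2),$$
which is nondegenerate modulo $p$. Also by (6.1), the forms $q_0,q_1,q_2$ are a basis of the binary quadratic forms over $\mathbb Z[1/6]$. Write
$$16(\xi^2-d^2)=\sum\mu_iq_i,\qquad32\,\xi d=\sum\nu_iq_i .$$
Choose an even integer $a_0>\max_i(|\mu_i|+|\nu_i|)$. With $(c_0,c_1,c_2)=(2,3,3)$, put
$$\delta_i=c_ia_0S+\mu_ix+\nu_iy .$$
Each $\delta_i$ is a fixed nonnegative combination of $S$, $S\pm x$ and $S\pm y$, so it can be adjoined at cost $O(1)$. The roots of $\det(\lambda q-\sum\delta_iq_i)$ are $a_0S\pm\sqrt{x^2+y^2}$. Apply Proposition 6.1 once for each root. ∎

For $0<\theta\le\pi/2$,
$$2\cos\tfrac\theta2=\sqrt{(1+\cos\theta)^2+\sin^2\theta},\qquad2\sin\tfrac\theta2=\sqrt{(1-\cos\theta)^2+\sin^2\theta}.$$
Suppose $\cos\theta$ and $\sin\theta$ are held with integer offset $S$. By adding $0$, $1$ or $2$ to the computed numbers, we can hold $1\pm\cos\theta$ and $\sin\theta$ with offset $S+1$. By Lemma 8.1 and halving, we can then hold $\cos\frac\theta2$ and $\sin\frac\theta2$ with offset $a_0(S+1)/2$. All of this costs $O(1)$.

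Start from $\theta=\pi/2$ with offset $2$. We conclude that $\cos(\pi/2^k)$ can be held in rank $O(k)$, with an integer offset $S_k\le2^{c_*k}$. Here $c_*\ge1$ is an absolute constant.

Now let $m$ be large and let $p\mid F_m$. Then $p\equiv1\pmod{2^{m+1}}$, so $p\ge7$. Let $j$ be the least integer with $2^j>c_*m+1$. Put
$$a=2^{2^j},\qquad k=m-j,\qquad\zeta=e^{\pi i/2^k}.$$
Then $k\ge1$, $a>2S_k$ and $\log a=O(m)$. So we can compute, in rank $O(m)$, the number
$$2\Bigl(S_k-\cos\frac\pi{2^k}\Bigr)+(a-2S_k)+\frac1a=\frac{(a-\zeta)(a-\zeta^{-1})}a .$$
The norm of $a-\zeta$ from $\mathbb Q(\zeta)$ to $\mathbb Q$ is $a^{2^k}+1=F_m$, which is divisible by $p$. The computed number is therefore a nonunit in the integral closure of $\mathbb Z_{(p)}$. Lemma 4.3(3) and Proposition 2.2(1) finish the proof. ∎

## References

- [Ab] N. Abe, *On Soergel bimodules*, arXiv preprint (2019). Published as *A bimodule description of the Hecke category*, Compos. Math. 157 (2021). Section numbers refer to the preprint.
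- [AMRW] P. Achar, S. Makisumi, S. Riche, G. Williamson, *Koszul duality for Kac–Moody groups and characters of tilting modules*, J. Amer. Math. Soc. 32 (2019).
- [An] H. H. Andersen, *Tilting modules for algebraic groups*, in: Algebraic Groups and Their Representations, Kluwer, 1998.
- [AJS] H. H. Andersen, J. C. Jantzen, W. Soergel, *Representations of quantum groups at a p-th root of unity and of semisimple groups in characteristic p: independence of p*, Astérisque 220 (1994).
- [BT] J. Baine, D. Tubbenhauer, *Torsion proliferation*, arXiv:2609.31781.
- [Do1] S. Donkin, *On tilting modules for algebraic groups*, Math. Z. 212 (1993).
- [Do2] S. Donkin, *The q-Schur Algebra*, Cambridge University Press, 1998.
- [EH] B. Elias, A. Hazi, *Matrix recursion for exotic realizations*, arXiv:2612.14064.
- [Fi] P. Fiebig, *An upper bound on the exceptional characteristics for Lusztig's character formula*, J. Reine Angew. Math. 673 (2012).
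- [JW] L. T. Jensen, G. Williamson, *The p-canonical basis for Hecke algebras*, arXiv:1510.01556.
- [Lu] G. Lusztig, *Some problems in the representation theory of finite Chevalley groups*, Proc. Sympos. Pure Math. 37 (1980).
- [LW] G. Lusztig, G. Williamson, *Billiards and tilting characters for $SL_3$*, SIGMA 14 (2018), 015.
- [RW] S. Riche, G. Williamson, *Tilting modules and the p-canonical basis*, Astérisque 397 (2018).
- [Sh1] I. E. Shparlinski, *On a question of Erdős and Graham*, Arch. Math. 78 (2002).
- [Sh2] I. E. Shparlinski, *Modular hyperbolas*, Jpn. J. Math. 7 (2012).
- [So1] W. Soergel, *Kazhdan–Lusztig polynomials and a combinatoric for tilting modules*, Represent. Theory 1 (1997); *Character formulas for tilting modules over Kac–Moody algebras*, Represent. Theory 2 (1998).
- [So2] W. Soergel, *On the relation between intersection cohomology and representation theory in positive characteristic*, J. Pure Appl. Algebra 152 (2000).
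- [Wi] G. Williamson, *Schubert calculus and torsion explosion*, with a joint appendix with A. Kontorovich and P. J. McNamara, J. Amer. Math. Soc. 30 (2017).
- [WY] A. Woo, A. Yong, *Governing singularities of Schubert varieties*, J. Algebra 320 (2008).
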